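# Smooth stratifications of singly exponential complexity by deflation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an algebraic set defined over a perfect field by equations of degree at most $d$ in $n$ variables. We partition it into smooth strata, each given by equations and one inequation of degree $n^{O(n)}d$. The strata of codimension $c$ have total degree at most $(n^{O(n)}d)^c$, which is the optimal order in $d$. Over the rationals the partition is computed in singly exponential time. Singly exponential smooth stratifications of semi-algebraic, semi-Pfaffian and semi-Noetherian sets follow. The earlier bounds were doubly exponential in $n$. As in the work of Gabrielov and Vorobjov, no frontier condition is imposed. The construction is a deflation that alternates selection and kerneling and adds no variable.

**Contents.** 1. Regular pieces and smooth stratifications. 2. What is proved here. 3. Comparison with earlier work. 4. Two properties of the Bezoutian. 5. Selection by interpolation. 6. Kerneling and the deflation list. 7. Each deflation lowers the dimension. 8. Estimate of the degrees of the strata. 9. Cost of the algorithm. 10. Real sets. 11. Example.

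## 1. Regular pieces and smooth stratifications

Giusti and Yakoubsohn [GY] make an isolated multiple root regular by alternating two operations on the equations, *selection* and *kerneling*. We apply this scheme to all the points of an algebraic set at once.

Throughout, $k$ is a perfect field with algebraic closure $\bar k$, $x=(x_1,\dots,x_n)$, and $n,d\ge2$. A *system* is a finite set $F\subset k[x]$. Its zero set in $\bar k^n$ is $V(F)$, and its Jacobian matrix is $DF$. *Components* are irreducible over $\bar k$, and *$k$-components* are irreducible over $k$. The degree of a locally closed set is the sum of the degrees of the components of its closure.

We write $I(X)_e$ for the space of polynomials of degree at most $e$ that vanish on $X$. If $X$ is defined over $k$, this space has a basis in $k[x]$, because $k$ is perfect.

We also fix $p\le n$ vector fields $\theta_1,\dots,\theta_p$ with coefficients in $k[x]$ of degree at most $d$. For $u=(u_1,\dots,u_c)$ we write $\Theta u$ for the matrix $(\theta_ju_i)$. These fields serve only in Section 10, and the reader may take $p=0$ until then.

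**Definition 1.** A *piece* is a set $C=V(G)\setminus V(g)$, presented by a system $G$ and a polynomial $g\in k[x]$. It is *regular* if it is nonempty and irreducible over $k$, say of codimension $c$, and if the $k$-span of $G$ contains $u_1,\dots,u_c$ such that:

1. some $c\times c$ minor of $Du$ has no zero on $C$;
2. $\Theta u$ has constant rank $r$ on $C$, and one of its $r\times r$ minors has no zero on $C$.

An empty minor equals $1$. By the Jacobian criterion, a regular piece is smooth and is open in $V(u)$.

**Definition 2.** A *smooth stratification* of $V(F)$ is a finite partition of $V(F)$ into regular pieces.

The closure of a stratum is not required to be a union of strata. Such partitions go back to Whitney [Wh], and are called smooth or *weak* stratifications in [GV].

## 2. What is proved here

The classical way to stratify is to remove the smooth points and start again on the singular locus. One such step can square the degree of the equations (Section 11), and there may be $n$ steps. To our knowledge, every explicit general bound in the literature is at least doubly exponential in $n$, and it has remained open whether a singly exponential bound holds.

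We show that it does. Put
$$\Delta=2(5n^3)^n\,d .$$

1. If $F$ has degree at most $d$, then $V(F)$ has a smooth stratification presented by polynomials of degree at most $\Delta$. The strata of codimension $c$ have total degree at most $2(n\Delta)^c$. This holds in every characteristic (Theorem 3).
2. For $s$ integer equations of bit size $\tau$, the stratification is computed in deterministic time $(s\tau)^{O(1)}d^{\,n^{O(1)}}$ (Theorem 4).
3. Semi-algebraic, semi-Pfaffian and semi-Noetherian sets have smooth stratifications of singly exponential size. The degrees are linear in those of the input (Theorem 5 and Corollary 1).

In [GY], selection differentiates each equation until its gradient is nonzero at the root. Kerneling then adjoins a Schur complement of the Jacobian matrix, whose entries are Jacobian minors up to a unit, and the multiplicity drops. Iterating this as it stands is too costly here. A kerneling can multiply the degree by $n$, and the multiplicity, which bounds the number of steps, can be $d^n$.

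We therefore change both operations. Selection adjoins all polynomials of degree at most $2n^2d$ that vanish on the components not yet treated. A dimension count shows that **at least one of these components becomes generically regular, whatever its multiplicity was** (Section 5). Kerneling adjoins a polynomial that behaves like a Jacobian minor on this component and vanishes on the remaining ones (Section 6).

The components are removed one after another in this way, and the degrees do not accumulate from one component to the next. What is left has smaller dimension (Section 7). So there are at most $n$ rounds, each multiplying the degree by $5n^3$.

## 3. Comparison with earlier work

Cylindrical algebraic decomposition gives smooth cells, but their number and degrees are doubly exponential in $n$ (see [BPR], [Ba]). Chazelle, Edelsbrunner, Guibas and Sharir [CEGS] reduce the number of cells to $s^{O(n)}$ for $s$ polynomials when $n$ and $d$ are fixed. The degrees remain doubly exponential. Rannou [Ra] computes Whitney stratifications in time doubly exponential in their depth. These constructions give more than smoothness. We claim neither cells nor the Whitney conditions.

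Gabrielov and Vorobjov [GV] study the problem considered here, for semi-Pfaffian sets and in particular for semi-algebraic sets. They use iterated Jacobian determinants. For a chain of order $\rho$ and degrees $(\alpha,\beta)$, their degree bound has the form $(\alpha+\beta+1)^{(\rho+2)^{O(n)}}$. Theorem 5 replaces it by $(n+\rho)^{O(n+\rho)}(\alpha+\beta)$, and does not need the chain to be triangular.

The closest algebraic result is Chistov's [Ch2]. In characteristic zero he constructs local parameters for the components, and a smooth stratification with at most $C(n)d^{n(n+1)/2}$ strata of degree at most $C(n)d^n$. We know of no singly exponential estimate for his $C(n)$, and the related construction in [CK] gives bounds of the form $d^{2^{n(1+o(1))}}$. Theorem 3 has a singly exponential constant. It also lowers the number of strata, and even the sum of their degrees, to $O_n(d^n)$.

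Deflation without new variables was used before [GY] by Lecerf [Le]. Hauenstein and Wampler [HW] use Jacobian minors to deflate non-isolated solutions.

Several of our tools are known. The duality given by the Bezoutian is that of Scheja and Storch [SS], and degree bounds for traces appear in [SaS]. Lemma 1 is due to Chardin [Cha]. Lower bounds for Hilbert functions in the equidimensional case are due to Chardin and Philippon [CP] and to Sombra [So]; Lemma 2 is a bound of this kind for all dimensions at once. Section 10 views Noetherian functions as polynomials on an integral manifold, as in [GK], and uses strata adapted to a distribution, as in [MR].

## 4. Two properties of the Bezoutian

In this section and the next we work over $\bar k$.

### 4.1. General coordinates

Write $\pi_m(x)=(x_1,\dots,x_m)$. Given finitely many irreducible varieties, choose general linear coordinates. Let $W$ be one of the varieties, of dimension $m$ and degree $\delta$. Its projective closure avoids $x_0=\dots=x_m=0$, and $\pi_m|_W$ is étale at some smooth point.

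Hence $\pi_m|_W$ is finite and separable of degree $\delta$, and the homogeneous coordinate ring of $W$ is a finite graded extension of $\bar k[x_0,\dots,x_m]$. We use two consequences.

- **(G1)** Above each point of a dense open subset of $\bar k^m$, the variety $W$ has exactly $\delta$ points, and $\pi_m|_W$ is étale at each of them.
- **(G2)** If $\deg g\le j$, the trace and the norm of $g|_W$ over $\bar k(x_1,\dots,x_m)$ are polynomials, of degree at most $j$ and $j\delta$ respectively.

### 4.2. Properties

Split the variables as $x=(t,z)$, with $z=(z_1,\dots,z_c)$. For $u_1,\dots,u_c$ of degree at most $e$, write
$$u_i(t,z)-u_i(t,w)=\sum_{j}u_{ij}(t,z,w)(z_j-w_j),\qquad \deg u_{ij}\le e-1 .$$
The *Bezoutian* $B=\det(u_{ij})$ has total degree at most $c(e-1)$, and $B(t,z,z)=\det(\partial u/\partial z)$. Cramer's rule gives
$$(z_j-w_j)B\in\big(u_i(t,z)-u_i(t,w):\ 1\le i\le c\big).\tag{1}$$

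The first property concerns one isolated point. We write $\mathcal O_\zeta$ for the local ring at a point $\zeta$.

**Proposition 1.** *Let $\xi$ be an isolated zero of a system $F\subset\bar k[z_1,\dots,z_c]$ of degree at most $d$. Every element of $\mathcal O_\xi/(F)$ is the class of a polynomial of degree at most $c(d-1)$ whose class in $\mathcal O_\zeta/(F)$ is zero for all $\zeta\ne\xi$.*

*Proof.* Choose $c$ linear combinations $u$ of $F$ for which $\xi$ is still isolated. It suffices to prove the statement for $u$. Let $A=\mathcal O_\xi/(u)$, and let $A^*$ be its linear dual, with its natural $\bar k[z]$-module structure.

For $\lambda\in A^*$, let $q_\lambda(z)$ be obtained by applying $\lambda$ to $B(z,w)$ in the variables $w$. Then $\deg q_\lambda\le c(d-1)$. By (1), $z_jq_\lambda\equiv q_{z_j\lambda}$ modulo $(u)$. Thus $\lambda\mapsto q_\lambda$ defines a $\bar k[z]$-linear map $A^*\to\mathcal O_\zeta/(u)$ for every $\zeta$.

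If $\zeta\ne\xi$, a power of some $z_j-\xi_j$ kills $A^*$ and is a unit at $\zeta$. So the map is zero.

Let $\zeta=\xi$. Every nonzero submodule of $A^*$ contains the evaluation at $\xi$, whose image is $B(z,\xi)$. Wiebe's lemma [Wi] says that if $u_i=\sum_j a_{ij}(z_j-\xi_j)$ is a system of parameters of $\mathcal O_\xi$, then $\det(a_{ij})$ generates the socle of $A$. So $B(z,\xi)\ne0$ in $A$, and the map is injective. It is onto because $\dim A^*=\dim A$. ∎

The second property confines a Jacobian minor to one component.

**Proposition 2.** *Let $u_1,\dots,u_c\in\bar k[x]$ have degree at most $e$. Let $W$ be a component of $V(u)$ of codimension $c$, and let $J$ be a $c\times c$ minor of $Du$. There is a polynomial $T$ of degree at most $c(e-1)$ such that $T=J$ on $W$ and $T=0$ on $V(u)\setminus W$.*

*Proof.* The polynomials $J$ for which such a $T$ exists form a vector space. For an $n\times c$ matrix $A$, the Cauchy–Binet formula writes $\det(Du\,A)$ as a combination of the minors of $Du$, whose coefficients are the maximal minors of $A$. As $A$ ranges over a dense open set, these coefficient vectors span the whole space.

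So it is enough to treat $J=\det(\partial u/\partial z)$, in coordinates $(t,z)$ that are general for all components of $V(u)$. Regard $(t,w)$ as the coordinates on $W$, and take the trace over $\bar k(t)$ of the coefficient of each monomial in $z$:
$$T(t,z)=\operatorname{Tr}B(t,z,w).$$
By (G2), $T$ is a polynomial of degree at most $c(e-1)$. For $t$ in the open set of (G1),
$$T(t,z)=\sum_{w:\,(t,w)\in W}B(t,z,w).$$

If $(t,z)\in V(u)$, then by (1) all terms with $w\ne z$ vanish. Hence $T(t,z)=J(t,z)$ when $(t,z)\in W$, and $T(t,z)=0$ otherwise. Every component of $V(u)$ has dimension at least $n-c$, so it dominates the $t$-space. The two identities therefore extend by density. ∎

## 5. Selection by interpolation

Let $F$ have degree at most $d$, and put
$$e=2n^2d,\qquad e'=e-n(d-1).$$
Let $X$ be a nonempty union of components of $V(F)$, possibly of different dimensions. At any point of a component $W$ of $X$, the differentials of the elements of $I(X)_e$ have rank at most $\operatorname{codim}W$.

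**Definition 3.** The component $W$ is *selected* in $X$ if this rank equals $\operatorname{codim}W$ at some point of $W$.

**Theorem 1.** *At least one component of $X$ is selected.*

The proof compares two estimates for the codimension $H$ of $I(X)_e$ in the space of polynomials of degree at most $e$. The sums below run over the components $W$ of $X$.

**Lemma 1.** $\displaystyle H\le\sum_W\deg W\binom{e+\dim W}{\dim W}$.

*Proof.* It suffices to treat one component $W$, of dimension $m$ and degree $\delta$. Take a fibre as in (G1), above a point $a$. Requiring $g|_W$ to vanish to order $e+1$ at its $\delta$ points imposes at most $\delta\binom{e+m}{m}$ linear conditions on $g$.

If these hold, the norm of $g|_W$ vanishes to order $\delta(e+1)$ at $a$. If also $\deg g\le e$, this norm has degree at most $\delta e$ by (G2). So the norm is zero, and $g|_W=0$. ∎

**Lemma 2.** *If no component of $X$ is selected, then*
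$$H\ge2\sum_W\deg W\binom{e'+\dim W}{\dim W}.$$

*Proof.* All components have dimension less than $n$, since $\bar k^n$ would be selected. Take general coordinates. For $0\le m<n$, choose a dense open set $O_m\subset\bar k^m$ above which each $m$-dimensional component of $X$ satisfies (G1) and meets no other component of $V(F)$.

*Nested grids.* Choose distinct scalars $a_{ij}$, for $1\le i\le n$ and $0\le j\le e'$, and put
$$\mathcal G_m=\{(a_{1\gamma_1},\dots,a_{m\gamma_m}):\ \gamma\in\mathbb N^m,\ |\gamma|\le e'\}.$$
For general $a_{ij}$ we have $\mathcal G_m\subset O_m$ for all $m$. The grid $\mathcal G_m$ has $\binom{e'+m}{m}$ points, and $\pi_m(\mathcal G_{m'})\subset\mathcal G_m$ for $m'\ge m$.

Every function on $\mathcal G_m$ is the restriction of a polynomial of degree at most $e'$. Indeed, the Newton polynomials $\prod_i\prod_{j<\gamma_i}(x_i-a_{ij})$ have a triangular evaluation matrix with nonzero diagonal.

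*Two conditions at each point.* Let $\Gamma_m$ be the set of points above $\mathcal G_m$ on the $m$-dimensional components of $X$. The sets $\Gamma_m$ are disjoint, and their union $\Gamma$ has $\sum_W\deg W\binom{e'+\dim W}{\dim W}$ points.

At $\xi\in\Gamma_m$, the differentials of $I(X)_e$ have rank less than $n-m$. So they all kill some nonzero vector $v_\xi\in\ker\pi_m$. The homomorphism
$$\phi_\xi:\bar k[x]\to\bar k[\varepsilon]/(\varepsilon^2),\qquad g\mapsto g(\xi+\varepsilon v_\xi),$$
is onto. It kills $x_i-\xi_i$ for $i\le m$, and it kills $I(X)_e$, which contains $F$. It remains to show that $(\phi_\xi)_{\xi\in\Gamma}$ is onto already in degree $e$, for then $H\ge2|\Gamma|$.

*Independence.* Fix $\xi\in\Gamma_m$ and a value $b\in\bar k[\varepsilon]/(\varepsilon^2)$. The point $\xi$ is isolated in the slice of $V(F)$ above $a=\pi_m(\xi)$. Apply Proposition 1 to the system $F(a,\cdot)$. It gives $q(x_{m+1},\dots,x_n)$, of degree at most $n(d-1)$, such that $\phi_\xi(q)=b$ and $q$ is zero in every other local algebra of this slice.

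Let $R(x_1,\dots,x_m)$ have degree at most $e'$, equal $1$ at $a$, and vanish on the rest of $\mathcal G_m$. Then $\deg(Rq)\le e$ and $\phi_\xi(Rq)=b$.

Now let $\zeta\in\Gamma_{m'}$, with $m'\ge m$ and $\zeta\ne\xi$. Then $\pi_m(\zeta)\in\mathcal G_m$ and $v_\zeta\in\ker\pi_m$. If $\pi_m(\zeta)\ne a$, then $\phi_\zeta(R)=0$. If $\pi_m(\zeta)=a$, then $\phi_\zeta$ factors through the local algebra of the slice at $\zeta$, so $\phi_\zeta(q)=0$.

In both cases $\phi_\zeta(Rq)=0$. We can therefore prescribe the values on $\Gamma_{n-1}$, then on $\Gamma_{n-2}$, and so on, without changing the values already obtained. ∎

*Proof of Theorem 1.* For $m\le n$,
$$\binom{e'+m}{m}\Big/\binom{e+m}{m}=\prod_{i=1}^m\Big(1-\frac{n(d-1)}{e+i}\Big)\ge1-\frac{n^2(d-1)}{e}>\frac12 .$$
If no component were selected, Lemmas 1 and 2 would contradict each other. ∎

**Remark 1.** One cannot replace "at least one" by "every". See Section 11.

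## 6. Kerneling and the deflation list

Let $F\subset k[x]$ have degree at most $d$, with $\emptyset\ne V(F)\ne\bar k^n$, and keep $e=2n^2d$. When $X$ is defined over $k$, the conjugates of a selected component are also selected. By repeated use of Theorem 1, we number the $k$-components $W_1,\dots,W_q$ of $V(F)$ so that $W_a$ is selected in
$$X_a=W_a\cup W_{a+1}\cup\dots\cup W_q .$$

**Definition 4.** The $a$-th *selection* is a basis $L_a\subset k[x]$ of $I(X_a)_e$.

Let $c=\operatorname{codim}W_a$. Choose $u_1,\dots,u_c$ in the $k$-span of $L_a$, and a $c\times c$ minor $J$ of $Du$ that is not identically zero on $W_a$. Let $M$ be a minor of $\Theta u$ of the largest size that is not identically zero on $W_a$. Put
$$Y_a=\overline{V(u)\setminus W_a}\ \cup\ V(u,JM).$$

**Definition 5.** A *kerneling polynomial* for $W_a$ is a polynomial $K_a\in k[x]$, of degree at most $5n^3d$, that vanishes on $Y_a$ but not identically on $W_a$.

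**Proposition 3.** *Every basis in $k[x]$ of $I(Y_a)_{5n^3d}$ contains a kerneling polynomial.*

*Proof.* Let $W$ be a component of $W_a$. As $J$ and $M$ lie in $k[x]$, their product is not identically zero on $W$. In particular, $W$ is a component of $V(u)$ of codimension $c$.

Take $T$ from Proposition 2. Then $TM$ vanishes on $V(u)\setminus W$ and equals $JM$ on $W$. So it vanishes on $Y_a$ but not on $W_a$. Its degree is at most $ne+n(e+d)\le5n^3d$. Hence some element of the basis does not vanish on $W_a$. ∎

**Definition 6.** A *deflation list* of $F$ is the sequence of polynomials
$$(g_1,\dots,g_\ell)=(L_1,\ K_1,\ L_2,\ K_2,\ \dots,\ L_q,\ K_q,\ 1).$$
It partitions $V(F)$ into the pieces $P_i=V(F,g_1,\dots,g_{i-1})\setminus V(g_i)$. The index $i$ is *final* if it is the position of some $K_a$.

Table 1 iterates this construction. Put $d_j=(5n^3)^jd$. In round $j$, the construction is applied with $d_{j-1}$ in place of $d$.

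> **Table 1. Stratification by deflation**
>
> 1. Input: a system $F$. If $V(F)=\bar k^n$, return this single stratum. If $V(F)=\emptyset$, return none.
> 2. Start with the one active piece $(F,1)$.
> 3. In each round, replace every active piece $(G,g)$ as follows.
>    - Compute a deflation list $g_1,\dots,g_\ell$ of $G$.
>    - Form the pieces $(G\cup\{g_1,\dots,g_{i-1}\},\ gg_i)$, and discard the empty ones.
>    - Those with $i$ final become strata. The others are active in the next round.
> 4. When no active piece is left, return the strata.

## 7. Each deflation lowers the dimension

The dimension takes the role that the multiplicity has in [GY].

**Theorem 2.** *Let $C=V(F)\setminus V(g)$ be nonempty, and let $P_1,\dots,P_\ell$ come from a deflation list of $F$.*

1. *If $i$ is final, then $C\cap P_i$ is empty or regular.*
2. *Otherwise, $C\cap P_i$ is empty or has dimension less than $\dim C$.*

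*Proof.* Let $i$ be the position of $K_a$. We show that
$$P_i=W_a\setminus V(K_a).\tag{2}$$

For $b\le a$, the elements of $L_b$ vanish on $X_b$, which contains $W_a$. For $b<a$, the polynomial $K_b$ vanishes on $V(L_b)\setminus W_b$. This set contains $W_a\setminus W_b$, which is dense in $W_a$. So every polynomial before $K_a$ in the list vanishes on $W_a$, and $P_i\supset W_a\setminus V(K_a)$.

Conversely, $L_a$ comes before $K_a$, and $K_a$ vanishes on $Y_a$. Hence
$$P_i\subset V(u)\setminus V(K_a)\subset W_a\setminus V(JM).$$
This proves (2). It also shows that $J$ and $M$ have no zero on $P_i$. The minors of $\Theta u$ larger than $M$ vanish on $W_a$, so assertion 1 follows.

By (2), the pieces with a non-final index lie in $\bigcup_a\big(W_a\cap V(K_a)\big)$. If $W_a$ meets $C$, then $\dim W_a\le\dim C$. Since $W_a$ is irreducible over $k$ and $K_a\in k[x]$, the set $W_a\cap V(K_a)$ is empty or of smaller dimension than $W_a$. This gives assertion 2. ∎

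## 8. Estimate of the degrees of the strata

**Theorem 3.** *Let $F\subset k[x]$ have degree at most $d$, and let $\Delta=2(5n^3)^nd$. The procedure of Table 1 stops after at most $n$ rounds. It returns a smooth stratification $\mathcal S$ of $V(F)$ such that:*

1. *every stratum is presented by polynomials of degree at most $\Delta$;*
2. *$\displaystyle\sum_{S\in\mathcal S}\deg S\cdot(n\Delta)^{\dim S}\le2(n\Delta)^n$.*

*In particular, there are at most $2(n\Delta)^n$ strata, and those of codimension $c$ have total degree at most $2(n\Delta)^c$.*

We use the classical weighted form of Bézout's inequality. Put $E=n\Delta$. For a locally closed set $C$, define the *weight*
$$\|C\|=\sum_Z\deg Z\cdot E^{\dim Z},$$
where $Z$ runs over the components of $\overline C$. The weight is subadditive, and it does not increase on passing to an open subset.

If $Z$ is irreducible and $g$ is a polynomial of degree at most $\delta$ that is not identically zero on $Z$, then Bézout's theorem gives
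$$\|Z\cap V(g)\|\le\frac\delta E\,\|Z\|.\tag{3}$$
Imposing the equations of $F$ one at a time, we get $\|V(F)\|\le E^n$.

**Lemma 3.** *Let $g_1,\dots,g_\ell$ have degree at most $\delta<E$, with $g_\ell=1$. For every locally closed set $C$,*
$$\sum_{i=1}^\ell\big\|C\cap V(g_1,\dots,g_{i-1})\setminus V(g_i)\big\|\le\frac{\|C\|}{1-\delta/E}.$$

*Proof.* We use induction on the dimension, starting from the empty set. By the two properties of the weight, we may assume that $C$ is closed and irreducible.

Let $i$ be the first index for which $g_i$ is not identically zero on $C$. The terms before the $i$-th are zero, and the $i$-th equals $\|C\|$. The later terms are those of $C\cap V(g_i)$. By (3) and the induction hypothesis, they add up to at most $\frac{\delta/E}{1-\delta/E}\|C\|$. ∎

*Proof of Theorem 3.* We may assume that $0\le\dim V(F)\le n-1$. By Theorem 2, the strata produced are regular, and the pieces active after round $j$ have dimension at most $n-1-j$. So none is left after round $n$.

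The polynomials adjoined in round $j$ have degree at most $d_j$. The inequation of a stratum has degree at most $d_1+\dots+d_n\le2d_n=\Delta$. This proves assertion 1.

Finally, $d_n/E=1/(2n)$. By Lemma 3, each round multiplies the total weight of the current partition by at most $(1-\frac1{2n})^{-1}$. Since $(1-\frac1{2n})^n\ge\frac12$, the final weight is at most $2E^n$. ∎

**Remark 2.** The order $d^c$ cannot be improved. Take $c$ separable polynomials of degree $d$, the $i$-th in the variable $x_i$ alone. They define $d^c$ affine subspaces of codimension $c$, and each is a component of the closure of some stratum.

## 9. Cost of the algorithm

**Theorem 4.** *Let $k=\mathbb Q$. Suppose that $F$ has $s$ elements, and that $F$ and the fields $\theta_j$ have integer coefficients of bit size at most $\tau$. A stratification as in Theorem 3 can be computed deterministically in $(s\tau)^{O(1)}d^{\,n^{O(1)}}$ bit operations. Its coefficients have bit size at most $\tau\Delta^{O(n^2)}$.*

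We rely on two published results.

- **(A)** [Ch1], [Gr]. From $s$ integer polynomials of degree at most $d$ and bit size at most $\tau$, one computes a generic point of each $\mathbb Q$-component in time $(s\tau)^{O(1)}d^{\,n^{O(1)}}$. A generic point is a presentation $\mathbb Q(t_1,\dots,t_m)[\eta]$ of the function field, with expressions for the coordinates. All its degrees are at most $d^{\,n^{O(1)}}$.
- **(B)** The arithmetic Bézout inequality [KPS]. Consider a system over $\overline{\mathbb Q}$ of degree at most $d$, whose coefficients jointly have absolute logarithmic height at most $\tau$, with $\tau\ge1$. Its isolated zeros have height at most $\tau(nd)^{O(n)}$.

Since there are $n$ rounds, we need the bit size to grow only linearly in each.

**Lemma 4.** *Let $X$ be defined over $\mathbb Q$. Suppose that it is a finite union of varieties, each a component of the zero set of some integer system of degree at most $d$ and bit size at most $\tau$. For any $e\ge1$, the reduced echelon basis of $I(X)_e$, cleared of denominators, has bit size at most $\tau(nde)^{O(n)}$.*

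*Proof.* Let $W$ be one of these varieties, of dimension $m$, and let $G$ be the corresponding system. Choose $m$ coordinates that give a dominant map $W\to\mathbb C^m$.

On a dense open subset of $W$, each point is isolated in its fibre in $V(G)$. The points of this subset whose $m$ chosen coordinates are roots of unity are Zariski dense in $W$. Roots of unity have height zero, so by (B) these points have height at most $h=\tau(nd)^{O(n)}$.

Thus $I(X)_e$ is the kernel of a matrix with $\nu\le\binom{e+n}{n}$ independent rows, each listing the values of the monomials at a point of height at most $h$. The vector of its maximal minors has projective height at most $\nu eh+\log\nu!$.

The kernel is defined over $\mathbb Q$. So this vector is proportional to a primitive integer vector, whose entries have logarithmic size within the same bound. By Cramer's rule, the coefficients of the echelon basis are, up to sign, quotients of these integers with a common denominator. ∎

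*Proof of Theorem 4.* Consider an active piece $(G,g)$, and apply (A) to $G$. Substituting a generic point of a $\mathbb Q$-component $W$ into the monomials gives linear equations for $I(W)_e$, for any $e\le\Delta$. Intersecting these spaces handles unions of components. It also lets us test whether a polynomial vanishes on a component, and hence whether a piece is empty.

For $L_a$ we take the echelon basis, and we choose $u$ among its elements. Generic ranks and the minors $J$, $M$ are found by enlarging a nonvanishing minor one row and one column at a time. This also tells us which components are selected. We then apply (A) to $u$ and to $(u,JM)$, compute the echelon basis of $I(Y_a)_{d_j}$, where $j$ is the current round, and take $K_a$ from it by Proposition 3.

Suppose $G$ has bit size $\tau'\ge\tau$. Each $X_a$ is a union of components of $V(G)$ itself, so Lemma 4 bounds the bit size of $L_a$ by $\tau'\Delta^{O(n)}$, uniformly in $a$. A second application of Lemma 4, to $Y_a$, gives a bound of the same form for $K_a$. After $n$ rounds the bit size is at most $\tau\Delta^{O(n^2)}$.

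Each list has length $\Delta^{O(n)}$, and by the weight estimate each round has at most $2(n\Delta)^n$ nonempty pieces. The total time is therefore $(s\tau)^{O(1)}\Delta^{n^{O(1)}}$. Since $\Delta\le d^{O(n^2)}$, the theorem follows. ∎

## 10. Real sets

**Definition 7.** Let $\Omega\subset\mathbb R^n$ be open. Analytic functions $\varphi=(\varphi_1,\dots,\varphi_\rho)$ on $\Omega$ form a *Noetherian chain* of degree $\alpha\ge1$ if
$$\partial\varphi_i/\partial x_j=A_{ij}(x,\varphi)$$
for real polynomials $A_{ij}(x,y)$ of degree at most $\alpha$. A *Noetherian function* of degree at most $\beta$ is a function $P(x,\varphi(x))$ with $\deg P\le\beta$.

Pfaffian functions are the case where $A_{ij}$ involves only $x,y_1,\dots,y_i$. Polynomials are the case $\rho=0$.

**Theorem 5.** *Let $f_1,\dots,f_s$ be Noetherian functions of degree at most $\beta$ for such a chain. Put $N=n+\rho$ and $\Delta'=2(5N^3)^N\max(2\alpha,\beta)$. Then $\Omega$ has a partition into at most $s^N(\Delta')^{O(N)}$ analytic submanifolds $\Sigma$ such that:*

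1. *each $\Sigma$ is defined by fixing the signs of $f_1,\dots,f_s$, together with equations and one inequation that are Noetherian of degree at most $\Delta'$ for the same chain;*
2. *if $\Sigma$ has codimension $r$, it is open in the zero set of $r$ such functions, whose differentials are independent at every point of $\Sigma$.*

*Proof.* Write $f_i=P_i(x,\varphi)$. Let $\Lambda\subset\mathbb R^N$ be the graph of $\varphi$, and put
$$\theta_j=\frac{\partial}{\partial x_j}+\sum_iA_{ij}\frac{\partial}{\partial y_i},\qquad 1\le j\le n .$$
These fields are pointwise independent, and $\partial_j\big(P(x,\varphi)\big)=(\theta_jP)(x,\varphi)$ for every polynomial $P$. The coefficients $\theta_jA_{il}-\theta_lA_{ij}$ of the brackets $[\theta_j,\theta_l]$ have degree at most $2\alpha$. They vanish on $\Lambda$, because mixed partial derivatives commute.

The polynomials $P_i$ realize at most $s^NO(\beta)^N$ sign vectors on $\mathbb R^N$ [BPR, Ch. 7]. For each such vector $\sigma$, let $F_\sigma$ consist of the bracket coefficients and the $P_i$ with $\sigma_i=0$. Apply Theorem 3 to $F_\sigma$, in $N$ variables, with $k=\mathbb R$ and these vector fields. For each stratum $S$, put
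$$\Sigma=\{x\in\Omega:\ \operatorname{sign}f(x)=\sigma,\ (x,\varphi(x))\in S\}.$$
The nonempty sets $\Sigma$ partition $\Omega$, their number is as stated, and assertion 1 holds.

We turn to assertion 2. Let $u$ and $r$ be attached to $S$ by Definition 1. The real part $S_{\mathbb R}$ is an analytic manifold with tangent spaces $\ker Du$. The intersections of these spaces with the span of the $\theta_j$ form a distribution $\mathcal E$ on $S_{\mathbb R}$, of constant rank $n-r$.

The bracket of two sections of $\mathcal E$ is tangent to $S_{\mathbb R}$. It also lies in the span of the $\theta_j$, since $[\theta_j,\theta_l]=0$ on $S$. So $\mathcal E$ is involutive. By Frobenius' theorem, each point $z\in S_{\mathbb R}\cap\Lambda$ lies on a small connected integral manifold $Q\subset S_{\mathbb R}$ of dimension $n-r$.

Along a smooth path $(x(t),y(t))$ in $Q$ starting at $z$, both $y(t)$ and $\varphi(x(t))$ solve
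$$\dot y_i=\sum_jA_{ij}(x(t),y)\,\dot x_j$$
with the same initial value. Hence $Q\subset\Lambda$.

Number the $u_i$ so that the nonvanishing minor of $\Theta u$ involves $u_1,\dots,u_r$. Then
$$Q\ \subset\ S_{\mathbb R}\cap\Lambda\ \subset\ \Lambda\cap\{u_1=\dots=u_r=0\}.$$
The functions $u_i(x,\varphi)$, for $i\le r$, have independent differentials at $z$. So near $z$ the last set is a manifold of dimension $n-r$, and the three sets coincide there. The strict sign conditions are open, which completes the proof. ∎

**Corollary 1.** *Given $s$ polynomials in $\mathbb Z[x]$ of degree at most $d$ and bit size at most $\tau$, one can compute in time $\tau^{O(1)}(sd)^{n^{O(1)}}$ a partition of $\mathbb R^n$ into connected semi-algebraic analytic submanifolds on which all these polynomials have constant sign.*

*Proof.* The realizable sign vectors can be listed within this time [BPR, Ch. 13]. For each of them, Theorem 4 computes the sets $\Sigma$ of Theorem 5, with $\rho=0$.

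The connected components of a set defined by $s'$ polynomials of degree $d'$ and bit size $\tau'$ can be described in time $\tau'^{\,O(1)}(s'd')^{n^{O(1)}}$ [BPR, Ch. 16]. Apply this once to each $\Sigma$. ∎

**Corollary 2.** *Let $F\subset\mathbb R[x]$ have degree at most $d$. In the complex Zariski closure of $V(F)\cap\mathbb R^n$, the components of codimension $c$ have total degree at most $2(n\Delta)^c$.*

*Proof.* Each stratum of Theorem 3 is smooth and irreducible over $\mathbb R$, so its real part is empty or Zariski dense in it. The closure in question is thus a union of closures of strata. ∎

Roy and Vorobjov [RV] bound the degree of this closure by $O(d)^{2n}$. Corollary 2 has a larger constant in $n$, but the optimal exponent of $d$.

## 11. Example

Take $k=\mathbb Q$, $p=0$, coordinates $(t,y,z)$ and an integer $b\ge72$. For $1\le i,j\le b$, put $Q_i=y-(t+i)z$ and $H_j=y-jbz$. Consider the system
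$$f_1=\prod_iQ_i,\qquad f_2=\prod_jH_j,$$
of degree $d=2b$. Its zero set $X$ consists of the axis $W=\{y=z=0\}$ and the $b^2$ lines
$$W_{ij}=\{t=jb-i,\ y=jbz\}.$$

### 11.1. The singular locus

The lines $W_{ij}$ meet the axis at $t=0,1,\dots,b^2-1$, and these points form the singular locus of $X$. Any system defining them contains a polynomial that is not identically zero on $W$. That polynomial has degree at least $b^2=d^2/4$. So the classical procedure already squares the degree at its first step.

### 11.2. The deflation

Here $e=36b$. The $2\times2$ Jacobian minors formed from $I(X)_e$ have degree less than $72b\le b^2$, and they vanish at the $b^2$ singular points. Hence they vanish on $W$, and the axis is not selected in $X$.

Each line $W_{ij}$ is selected, with $u=(f_1,f_2)$. On this line, the minor in the variables $(t,y)$ equals
$$K_{ij}=-z\prod_{i'\ne i}Q_{i'}\prod_{j'\ne j}H_{j'}.$$
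This polynomial has degree $3b-2$ and vanishes on all the other components. On $W_{ij}$ it is a nonzero constant times $z^{2b-1}$. It is therefore a kerneling polynomial, and it gives the stratum $W_{ij}\setminus W$.

Once these lines are removed, the selection contains $y$ and $z$, and the whole axis becomes one stratum. A single round gives $b^2+1$ smooth strata, presented in degree $O(d)$. The equations of the $b^2$ singular points are never formed.

## References

- [Ba] S. Basu, *Algorithms in real algebraic geometry: a survey*, arXiv:1409.1534.
- [BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.
- [Cha] M. Chardin, *Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique*, Bull. Soc. Math. France 117 (1989).
- [CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999); erratum, 11 (2002).
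- [CEGS] B. Chazelle, H. Edelsbrunner, L. Guibas, M. Sharir, *A singly exponential stratification scheme for real semi-algebraic varieties and its applications*, Theoret. Comput. Sci. 84 (1991).
- [Ch1] A. L. Chistov, *Algorithm of polynomial complexity for factoring polynomials and finding the components of varieties in subexponential time*, J. Soviet Math. 34 (1986).
- [Ch2] A. L. Chistov, *Efficient smooth stratification of an algebraic variety in zero characteristic and its applications*, J. Math. Sci. 113 (2003), 689–717.
- [CK] A. L. Chistov, M. Karpinski, *Complexity of deciding solvability of polynomial equations over p-adic integers*, Report 85183, University of Bonn, 1997.
- [GK] A. Gabrielov, A. Khovanskii, *Multiplicity of a Noetherian intersection*, Amer. Math. Soc. Transl. (2) 186 (1998).
- [GV] A. Gabrielov, N. Vorobjov, *Complexity of stratifications of semi-Pfaffian sets*, Discrete Comput. Geom. 14 (1995).
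- [GY] M. Giusti, J.-C. Yakoubsohn, *Approximation numérique de racines isolées multiples de systèmes analytiques*, arXiv preprint, 2018.
- [Gr] D. Yu. Grigoriev, *Factorization of polynomials over a finite field and the solution of systems of algebraic equations*, J. Soviet Math. 34 (1986).
- [HW] J. Hauenstein, C. Wampler, *Isosingular sets and deflation*, Found. Comput. Math. 13 (2013).
- [KPS] T. Krick, L. M. Pardo, M. Sombra, *Sharp estimates for the arithmetic Nullstellensatz*, Duke Math. J. 109 (2001).
- [Le] G. Lecerf, *Quadratic Newton iteration for systems with multiplicity*, Found. Comput. Math. 2 (2002).
- [MR] R. Moussu, C. Roche, *Théorie de Hovanskii et problème de Dulac*, Invent. Math. 105 (1991).
- [Ra] E. Rannou, *The complexity of stratification computation*, Discrete Comput. Geom. 19 (1998).
- [RV] M.-F. Roy, N. Vorobjov, *The complexification and degree of a semi-algebraic set*, Math. Z. 239 (2002).
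- [SaS] J. Sabia, P. Solernó, *Bounds for traces in complete intersections and degrees in the Nullstellensatz*, Appl. Algebra Engrg. Comm. Comput. 6 (1995).
- [SS] G. Scheja, U. Storch, *Über Spurfunktionen bei vollständigen Durchschnitten*, J. Reine Angew. Math. 278/279 (1975).
- [So] M. Sombra, *Bounds for the Hilbert function of polynomial ideals and for the degrees in the Nullstellensatz*, J. Pure Appl. Algebra 117/118 (1997).
- [Wh] H. Whitney, *Elementary structure of real algebraic varieties*, Ann. of Math. 66 (1957).
- [Wi] H. Wiebe, *Über homologische Invarianten lokaler Ringe*, Math. Ann. 179 (1969).
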